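# A connectedness principle for torus actions in positive curvature, and Chern's question on fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Lefschetz-type theorem for the zeros of commuting Killing fields on a positively curved manifold. It yields global results under symmetry assumptions that do not depend on the dimension n. If a 6-torus acts isometrically, every abelian subgroup of odd order in the fundamental group is cyclic, and every abelian subgroup is cyclic if n ≢ 3 mod 4. The cyclicity conjecture of Wang and Kennard follows whenever (n+1)/2 is composite. An orientable even-dimensional manifold with a 9-torus action has the Euler characteristic of a rank one symmetric space.

## 1. Introduction

Throughout, $M^n$ is a closed connected Riemannian manifold of positive sectional curvature, and a torus $T=T^r$ acts on it effectively and isometrically.

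### Previous results

In 1965 Chern asked whether every abelian subgroup of the fundamental group of a positively curved manifold is cyclic. There are counterexamples containing $\mathbb Z_2^2$ [Sh] and $\mathbb Z_3^2$ [Ba, GSh]. Rong [Ro] proved that if $r\ge1$, then $\pi_1(M)$ has a cyclic subgroup whose index is bounded by a super-exponential function of $n$.

To my knowledge, all results that exclude $\mathbb Z_p^2$ for every odd prime $p$ require $r$ to grow linearly in $n$. The best are due to Kennard [Ke, Theorem C], extending work of Sun and Wang. They assume $r\ge\frac{n+3}{8}+1$ and $n\ge23$, or $r\ge\frac{n-1}{12}+3$ and $n\equiv1 \bmod 4$.

Wang [Wa] and Kennard [Ke] also made the following conjecture. Its bound is sharp [Ke, Example 4.8].

**Conjecture.** Let $n$ be odd and let $q$ be the least prime dividing $\frac{n+1}2$. If $r\ge\frac{n+1}{2q}+1$, then $\pi_1(M)$ is cyclic.

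It is known for $q=2$ [Wi] and $q=3$ [FRW]. It is also known when $M$ is covered by a homotopy sphere, and when $n\ge16q^2$ and $T$ has no fixed point [Ke, Theorem A].

Kennard, Wiemeler and Wilking [KWW1] obtained results with $r$ independent of $n$, and these were improved in [Ni, NW]. They determine the rational cohomology of each individual fixed-point component, and so give $\chi(M)>0$ in even dimensions. Controlling how the components fit together has required an extra hypothesis, such as vanishing odd Betti numbers [KWW1, Ni] or a condition on the isotropy groups [KWW2]. The upper bounds for $\chi(M)$ in [AK] need $r$ to grow with $n$.

### New results

**Theorem A.** Let $r\ge6$.

1. Every abelian subgroup of odd order in $\pi_1(M)$ is cyclic.
2. If $n$ is odd, every subgroup of odd order in $\pi_1(M)$ has a normal cyclic subgroup of some index $d$ with $d\mid\frac{n+1}2$ and $d\le\frac{n+1}{2r}$.
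3. If $n\not\equiv3\bmod4$, then $\pi_1(M)$ is the product of a cyclic 2-group and a group of odd order. Hence all its abelian subgroups are cyclic, and by [MTW] it acts freely and smoothly on a sphere.

**Corollary B.** The Conjecture holds whenever $\frac{n+1}2$ is composite.

*Proof.* By [Wi, FRW] we may assume $q\ge5$. Then $n\equiv1\bmod4$ and $r\ge q+1\ge6$. In Theorem A(2), $d$ divides $\frac{n+1}2$ and $d<q$, so $d=1$. Now apply A(3). ∎

**Theorem C.**

1. If $n$ is odd and $r\ge6$, the fixed set of every subtorus of $T$ is connected or empty.
2. If $n$ is even, $M$ is orientable and $r\ge9$, then $\chi(M)\in\{2,\ \frac n4+1,\ \frac n2+1\}$.

All of these rest on the following principle.

**Theorem D.** Let $\mathfrak s$ be a $k$-dimensional space of commuting Killing fields on $M$, and let $S(\mathfrak s)$ be its unit sphere for some inner product. Then the inclusion
$$\Sigma=\{(x,W): W(x)=0\}\ \subset\ M\times S(\mathfrak s)$$
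is $(k-2)$-connected.

The case $k=2$ says that $\Sigma\neq\emptyset$, which is the theorem of Berger and Sugahara.

Two cases are left open. I do not exclude $\mathbb Z_2^2$ when $n\equiv3\bmod4$. When $\frac{n+1}2$ is prime, the Conjecture predicts cyclicity for $r\ge2$, and I prove it only for $r\ge6$. The constants 6 and 9 use the preprints [NW] and [Ni]. With [KWW1] alone, the same proofs give 8 and 10.

## 2. Quoted results

A *rational sphere* (or *mod $p$ sphere*) is a closed manifold with the rational (or mod $p$) homology of a sphere. We set $\dim\emptyset=-1$, and circles count as positively curved. An inclusion $B\to Y$ is *maximally connected* if it is $(\dim B)$-connected.

**(F1)** An isometric torus action on a closed positively curved manifold has a fixed point in even dimensions, and an orbit of dimension at most one in odd dimensions (Berger, Sugahara; see [GS]). In odd dimensions the manifold is orientable, and isometries without fixed points preserve orientation (Synge, Weinstein). Elements of a torus preserve orientation, so by induction the fixed components of all its subgroups are again odd-dimensional.

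**(F2)** [Wi, Theorem 2.1] The inclusion of a closed totally geodesic submanifold of codimension $k$ in $M^n$ is $(n-2k+1)$-connected. If $N_1,N_2$ are two such submanifolds, of codimensions $k_1\le k_2$, then $N_1\cap N_2\to N_2$ is $(n-k_1-k_2)$-connected.

**(F3)** If $M$ is orientable, every fixed component of a subtorus of dimension at least 4 has the rational cohomology of a sphere, of $\mathbb{CP}^k$ or of $\mathbb{HP}^k$ [Ni, Theorem A]. If $n$ is odd, every fixed component of a subtorus of dimension at least 3 is a rational sphere [NW, Theorem B]. For subtori of dimension at least 5, both statements are [KWW1, Theorem A].

As in [KWW1], the second statement extends to a fixed component $F$ of any closed subgroup $A\subset T$ with $\dim A\ge3$. Choose $\dim A$ weights of $A$ at $F$ with independent differentials, and let $A'$ be their common kernel. Then $A/A'$ is a torus of dimension $\dim A$ that acts effectively on the component of $M^{A'}$ containing $F$.

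**(F4)** (Smith, Borel; see [Bo, Br].) The fixed set of a torus on a rational or mod $p$ sphere is a sphere of the same kind, or is empty. In odd dimensions it is therefore connected or empty. On a rational sphere $N$ we have Borel's formula
$$\dim N-\dim N^T=\sum_K(\dim N^K-\dim N^T),$$
where $K$ runs over the subtori of codimension one. The fixed set of $\mathbb Z_p$ on a mod $p$ sphere is a mod $p$ sphere or empty. For odd $p$, a $p$-group acting freely on a mod $p$ sphere is cyclic. The fixed components of a torus on a rational $\mathbb{CP}^k$ are rational complex projective spaces.

**(F5)** A finite set spanning a real projective space of dimension $d\ge4$ contains three non-collinear points whose plane contains no other point of the set. Indeed, by Hansen [Ha], some hyperplane spanned by the set has all but one of its points in a $(d-2)$-flat. Join the remaining point to a two-point line in that flat, which exists by the Sylvester–Gallai theorem. The use of such splittings in positive curvature comes from [KWW1, Ni, NW].

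**(F6)** [Da, Theorem D] A finite group acting freely and preserving orientation on a rational sphere of dimension $4k+1$ is the product of a cyclic 2-group and a group of odd order.

## 3. Proofs of Theorems D and C

### Proof of Theorem D

Define $f(x,W)=\frac12|W(x)|^2$ on $M\times S(\mathfrak s)$, and write $\|\cdot\|$ for the norm on $\mathfrak s$. We show that every critical point $(x,W)$ with $f>0$ has index at least $k-1$.

Let $J$ be the skew-symmetric map $X\mapsto\nabla_XW$ of $T_xM$. Criticality means that $JW=0$ and that $V(x)\perp W(x)$ for all $V\in T_WS(\mathfrak s)$. Since $V$ is a Killing field commuting with $W$,
$$\langle\nabla_XV,W\rangle=-\langle\nabla_WV,X\rangle=-\langle JV,X\rangle=\langle V,JX\rangle .$$
Hence $X\langle V,W\rangle=2\langle V,JX\rangle$. Together with the usual formula for the Hessian of $\frac12|W|^2$, this shows that the Hessian of $f$ in the direction $(X,V)$ is
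$$|JX|^2-R(X,W,W,X)+4\langle V,JX\rangle+|V|^2-\|V\|^2|W|^2 .$$

The linear map
$$W(x)^\perp\oplus T_WS(\mathfrak s)\to W(x)^\perp,\qquad (X,V)\mapsto JX+V(x),$$
has kernel of dimension at least $k-1$. On this kernel the Hessian equals
$$-2|V|^2-R(X,W,W,X)-\|V\|^2|W|^2,$$
which is negative definite. This proves the index bound.

Let $\varepsilon>0$ be a regular value. Approximating $f$ by a Morse function above level $\varepsilon$ shows that $\{f\le\varepsilon\}\to M\times S(\mathfrak s)$ is $(k-2)$-connected. These sublevel sets form a neighbourhood basis of $\Sigma$. In exponential coordinates $\Sigma$ is locally a finite union of linear subspaces, so it is a neighbourhood deformation retract. The theorem follows. ∎

A *stratum* is a fixed component of a subtorus. Its *rank* is the largest dimension of an orbit in it. A stratum of rank $k$ is a fixed component of a subtorus of dimension $r-k$. Two strata of ranks $k$ and $l$ that meet lie in a stratum of rank at most $k+l$.

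**Lemma 3.1.** If $r\ge3$, the union of the strata of rank at most 2 is connected.

*Proof.* There are finitely many isotropy algebras. Choose a 3-dimensional subspace $\mathfrak s\subset\mathfrak t$ that meets trivially those of codimension at least 3. The union in question is the projection of $\Sigma$ to $M$, and $\Sigma$ is connected by Theorem D. ∎

### Proof of Theorem C(1)

Consider the points whose orbits have dimension at most one. For two such points, write $x\sim y$ if they lie in the same component of the zero set of $\mathfrak t_x\cap\mathfrak t_y$.

A stratum of rank at most 3 is a rational sphere by (F3). By (F4), any two such points in it are related. If $x\sim y\sim z$, then all three lie in one component of the zero set of $\mathfrak t_x\cap\mathfrak t_y\cap\mathfrak t_z$. This component has rank at most 3, so $\sim$ is transitive.

Every nonempty intersection of strata contains such a point, by (F1). Lemma 3.1 therefore shows that all such points are related.

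Now let $H$ be a subtorus. Given two components of $M^H$, choose such points $x$ and $y$ in them. Since $\mathfrak h\subset\mathfrak t_x\cap\mathfrak t_y$ and $x\sim y$, the two components coincide. ∎

We record a consequence for $n$ odd and $r\ge6$. Put $2m_0=\dim M^T+1$. For a subtorus $K$ of codimension one, put $2m_K=\dim M^K-\dim M^T$. Then every subtorus $H$ satisfies
$$\dim M^H+1=2m_0+2\sum_{K\supset H}m_K. \tag{1}$$

If $M^T\ne\emptyset$, this is read off from the isotropy representation at a fixed point. If $M^H=\emptyset$, it is trivial. Otherwise $M^H$ contains a circle orbit, whose isotropy group has identity component $K_0\supset H$. The isotropy representation there gives
$$\dim M^H-\dim M^{K_0}=\sum_L(\dim M^L-\dim M^{K_0}),$$
where $L\supset H$ runs over the codimension-one subtori of $K_0$. Applying Borel's formula to each rational sphere $M^L$ gives (1).

### Proof of Theorem C(2)

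*Step 1: if $r\ge6$, any two fixed points lie in a stratum of rank at most one.*

First let $x,y$ be fixed points in a stratum $N$ of rank at most 2. By (F3), $H_T^*(N;\mathbb C)$ is generated over $H^*(BT;\mathbb C)$ by a single class $a$ of positive degree. Its restrictions $a_x,a_y$ are homogeneous polynomials on $\mathfrak t_{\mathbb C}$.

Suppose $a_x(W)=a_y(W)$. By the localization theorem, $x$ and $y$ lie in the same fixed component of the smallest subtorus whose complexified Lie algebra contains $W$. So the zero set of $a_x-a_y$, which has codimension at most one, is covered by the complexified Lie algebras of the kernels of the finitely many strata containing $x$ and $y$. One of these strata has rank at most one.

It follows that lying in a common stratum of rank at most one is a transitive relation on fixed points. Lemma 3.1 and (F1) finish the step.

*Step 2: let $r\ge6$ and let $F_0$ be a component of $M^T$. Suppose there is $k>0$ such that $\dim N=k(\chi(N)-1)$ for all strata $N\supset F_0$ of rank at most 2. Then $n=k(\chi(M)-1)$.*

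Let $N\supset F_0$ be any stratum, and let $N_i$ be the rank-one strata between $F_0$ and $N$. The isotropy representation at $F_0$ gives
$$\dim N-\dim F_0=\sum_i(\dim N_i-\dim F_0)=k\sum_{F\ne F_0}c_N(F)\,\chi(F).$$
Here $F$ runs over the components of $N^T$, and $c_N(F)$ is the number of $N_i$ containing $F$.

Suppose $N$ has rank 2. Then $c_N(F)\ge1$ by the proof of Step 1, $\chi(F)>0$, and the left side equals $k\sum_{F\neq F_0}\chi(F)$. So $c_N\equiv1$. Any two rank-one strata through $F_0$ lie in a stratum of rank 2, so $c_M\le1$. By Step 1, $c_M\equiv1$, and the claim follows.

*Step 3.* Let $r\ge9$. If all strata of rank at most 2 are rational complex projective spaces, apply Step 2 with $k=2$.

Otherwise let $N_0$ be one that is not. Then $\chi(M)\ge\chi(N_0)\ge2$, and we may assume $\chi(M)\ge3$. By Step 1, $N_0$ lies in a stratum $F_0$ of rank at most 3 with $\chi(F_0)\ge3$. This is a fixed component of a subtorus $T'$ of dimension at least 6. Every $T'$-stratum of rank at most 2 containing $F_0$ has $\chi\ge3$ and contains $N_0$. By (F3) and (F4) it is a rational quaternionic projective space. Apply Step 2 to $T'$ with $k=4$. ∎

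## 4. A lemma on circle actions

For a circle $S=U(1)$, let $s\in H^2(BS)$ be the first Chern class of the standard character.

**Lemma 4.1.** Let $S$ act on a closed connected oriented manifold $Y$. Suppose that $B=Y^S$ is connected, of codimension $2m>0$ and dimension $b\ge2m-1$. Suppose also that $B\to Y$ is maximally connected and that $S$ acts freely on the unit normal bundle of $B$.

Use $\mathbb F_p$ coefficients and put $D=Y^{\mathbb Z_p}\setminus B$. Let $\tilde e\in H_S^{2m}(Y)$ and $e\in H^{2m}(Y)$ be the classes dual to $B$.

- (a) $H^{2m}(Y)$ is spanned by $e$. If $e=0$, then $Y$ is a mod $p$ sphere.
- (b) A class in $H^{2m}_S(Y)$ that vanishes on $D$ is a multiple of $\tilde e$.
- (c) If $D=\emptyset$, then $Y$ is a mod $p$ sphere. Taking $p$ large, $Y$ is always a rational sphere.
- (d) The map $H_S^{2m}(Y)\to H^{2m}(Y)\oplus H_S^{2m}(B)$ is injective.

*Proof.* Put $U=Y\setminus B$. By duality and maximal connectivity, $H^j(U)=0$ for $j\ge2m$.

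(a) The Gysin map $H^{j-2m}(B)\to H^j(Y)$ is onto for $j\ge2m$, and classes on $B$ of degree less than $b$ extend to $Y$. So $H^j(Y)=e\,H^{j-2m}(Y)$ for $2m\le j<\dim Y$. If $e=0$, Poincaré duality finishes the proof.

(b) By the Smith inequalities, $H^j(D)=0$ for $j\ge2m$. Hence $H^j(U,D)=0$ for $j>2m$. By the Gysin sequence, multiplication by $s$ is injective on $H^j_S(U,D)$ for $j\ge2m$. These groups vanish for large $j$, because the isotropy groups on $U\setminus D$ are finite of order prime to $p$. So $H_S^{2m}(U,D)=0$. A class vanishing on $D$ therefore vanishes on $U$, and so is a multiple of $\tilde e$.

(c) By (b), $s^m$ is a multiple of $\tilde e$. It is nonzero because $B\neq\emptyset$. So $e=0$.

(d) We have $H^j(Y,B)=0$ for $j<2m$, so $H^{2m}_S(Y,B)\to H^{2m}(Y,B)$ is injective. Also $H_S^{2m-1}(B)\to H^{2m-1}(B)$ is onto. Now compare the two long exact sequences of the pair. ∎

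## 5. Joins

From now on $p$ is an odd prime, and $v$ is an extension of the $p$-adic valuation to $\overline{\mathbb Q}$. A *unit* is a number of valuation zero.

Let $\mathbb T=S_1\times S_2\times S_3$ be a product of three circles. For a $\mathbb T$-manifold $X$ and $I\subset\{1,2,3\}$, let $X_I$ be the fixed set of $\prod_{j\notin I}S_j$. Thus $X_{23}=X^{S_1}$ and $X_\emptyset=X^{\mathbb T}$.

**Definition.** A *join* is a closed connected positively curved manifold $X$ with an isometric, possibly ineffective, action of $\mathbb T$ and integers $m_1,m_2,m_3\ge1$ such that:

- (J1) $X_\emptyset=\emptyset$, and for $I\ne\emptyset$ the set $X_I$ is connected of dimension $2\sum_{i\in I}m_i-1$.
- (J2) Each $S_i$ acts freely on the unit normal bundle of $X^{S_i}$.

A join is *good* if, for every finite subgroup $A\subset\mathbb T$, each component of $X^A$ on which no $S_i$ acts trivially is a join. Such components are then good as well.

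The model to keep in mind is $S(E_1\oplus E_2\oplus E_3)/G$, where a finite group $G$ acts freely and unitarily. Sections 6 and 7 imitate the class equation of $G$ and the transfer to its centre, although no such group is available.

By (J2), the normal bundle $E_i$ of $X^{S_i}$ is a complex bundle of rank $m_i$ on which $S_i$ acts by scalars. By (J1), the normal bundle of $X_I$ is $\bigoplus_{j\notin I}E_j$. So an orientation of any one $X_I$ orients them all. For $\{i,j,l\}=\{1,2,3\}$, the bundle $E_j|_{X_i}$ is the normal bundle of $X_i$ in $X_{ij}$, and $S_l$ acts trivially on it.

**Lemma 5.1.** Let $X$ be a join with $m_1\le m_2\le m_3$.

- (a) The inclusions $X_1\to X_{12}$, $X_2\to X_{12}$ and $X_3\to X_{13}$ are maximally connected, and $\pi_1(X_{13})\cong\pi_1(X)$.
- (b) All $X_i$ and $X_{ij}$ are rational spheres.
- (c) If $\mathbb Z_p\subset S_1$ acts freely on $X_1$, then all $X_i$ are mod $p$ spheres.
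- (d) Every connected cover of $X$ is a join, and it is good if $X$ is.

*Proof.* (a) This follows from (F2). That result also shows that $X_{13}\to X$ is $2m_1$-connected, and that $X_{23}\to X$ is $c$-connected with $c=2(m_2+m_3-m_1)$.

(b) Lemma 4.1(c), applied to $S_1$, shows that $X_{12}$ and $X_{13}$ are rational spheres. Hence so are all $X_i$. It also follows that $H^j(X;\mathbb Q)=0$ for $0<j\le2m_1$, so $X_{23}$ is rationally null-homologous in $X$.

Suppose the top class of $X_{23}$ were a product of classes of degrees $0<j\le j'$. Since $j<m_2+m_3\le c$, the first factor extends to $X$. So $j>2m_1$, which gives $j'<c$, and the second factor extends too. Then the top class extends to $X$, a contradiction.

(c) Let $j\in\{2,3\}$. By Borel's formula, the only points of $X_{1j}$ with infinite isotropy in $S_1\times S_j$ are those of $X_1\cup X_j$. By (F1), every component of $X_{1j}^{\mathbb Z_p}\setminus X_j$ therefore meets $X_1$. So there are no such components. Apply Lemma 4.1(c) and (F4).

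(d) Each $S_i$ has a fixed point, so the action lifts to the cover $\tilde X$, and $\tilde X_I$ is the preimage of $X_I$. By (a), the sets $\tilde X_{13}$ and $\tilde X_3$ are connected, and hence so is $\tilde X_{23}$. By Lemma 4.1(c), $\tilde X_{13}$ is a rational sphere, so $\tilde X_1$ is connected. Then $\tilde X_{12}$ is connected, and so is $\tilde X_2$ by (a). Finally, each component of $\tilde X^A$ is a connected cover of a component of $X^A$. ∎

Let a circle $S$ act without fixed points on a closed oriented manifold $F^{2\mu-1}$. Write
$$\int_{F/S}:H_S^{2\mu-2}(F;\mathbb Q)\to\mathbb Q$$
for integration over the possibly ineffective orbifold $F/S$. The class dual to an orbit with isotropy group $C$ has integral $\pm1/|C|$. For the Hopf action, $\int s^{\mu-1}=1$.

**Lemma 5.2.** For an oriented join $X$, the number
$$\kappa(X)=\int_{X_i/S_i}s_i^{m_i-1}$$
is nonzero and independent of $i$.

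*Proof.* It is nonzero because $H^*_{S_i}(X_i;\mathbb Q)=\mathbb Q[s_i]/(s_i^{m_i})$.

By Alexander duality, $U=X_{ij}\setminus X_j$ has the rational homology of $S^{2m_i-1}$. The circle $S_i$ acts on $U$ without fixed points. By the Gysin sequence, some class in $H^{2m_i-1}(U;\mathbb Q)$ has fibre integral $s_i^{m_i-1}$. This class takes the value 1 on a normal sphere of $X_j$, and the value $\int_{X_i/S_i}s_i^{m_i-1}$ on $X_i$.

So the integral is the linking number of $X_i$ and $X_j$ in $X_{ij}$. Linking numbers of odd-dimensional submanifolds are symmetric. ∎

Passing to a cover multiplies $\kappa$ by the degree. In the model, $\kappa=1/|G|$.

## 6. A class equation

Let $X$ be a good join and put $\kappa=|\kappa(X)|$. Its *centre* $Z$ is the group of elements of $\mathbb T$ of $p$-power order that act trivially on $X$.

If $z=(z_1,z_2,z_3)\in Z$, then $z_i$ acts trivially on $X_i$ and acts on $E_j|_{X_i}$ by the scalar $z_j^{-1}$. So each projection $Z\to S_i$ is injective, and $Z$ is finite cyclic.

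A *sector of type $i$* is a pair $(\lambda,F)$, where $\lambda\in S_i$ has $p$-power order and $F$ is a component of $X_i^\lambda$.

A *cell* is a pair $(t,Q)$, where $t\in\mathbb T$ has $p$-power order and $Q$ is a component of $X^t$ on which no $S_i$ acts trivially. Then $Q$ is a good join. The three sectors $(t_i,Q_i)$ are the *vertices* of the cell.

Two sectors are *adjacent* if they are distinct vertices of one cell. A *class* is a connected component of the resulting finite graph.

Fix a sector $(t_i,F)$. The component $Q$ of $X^t$ containing $F$ gives a cell exactly when $t_j^{-1}$ is an eigenvalue of $t_i$ on $E_j|_F$ for both $j\ne i$. The multiplicity of this eigenvalue is $m_j(Q)$. The vertex $(t_j,Q_j)$ does not depend on the third coordinate of $t$, because $Q_{ij}$ is the component of $X_{ij}^{t_it_j}$ containing $F$. We conclude:

- The neighbours of type $j$ of $(t_i,F)$ correspond bijectively to the eigenvalues of $t_i$ on $E_j|_F$.
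- A sector and any two of its neighbours of different types are the vertices of a cell.

Suppose two sectors of the same type have a common neighbour. By the second statement they have common neighbours of both other types, and then they have the same neighbours. Thus **every class is a complete tripartite graph**.

By Lemma 5.2, $\kappa_g=|\kappa(Q)|$ is the same for all cells $Q$ of a class $g$. The group $Z$ acts on sectors by $(\lambda,F)\mapsto(z_i\lambda,F)$, and hence on classes. Let $Z_g$ be the stabilizer of $g$.

The *trivial class* consists of the three sectors $(1,X_i)$, and its stabilizer is trivial. The classes in its $Z$-orbit are called *central*. Every cell of a non-central class has $\dim Q<\dim X$.

**Proposition 6.1.** Either $v(|Z|\kappa)\ge0$, or there is a non-central class $g$ with $v(\kappa_g)\le v(|Z_g|\kappa)$.

*Proof.* We will find units $\epsilon_g$ such that
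$$\sum_g\epsilon_g\kappa_g\in\mathbb Z_{(p)}, \tag{2}$$
with terms that are constant on $Z$-orbits. The central classes then contribute a term of valuation $v(|Z|\kappa)$. If this is negative, some other orbit contributes a term whose valuation is at most as large. That is the assertion.

*The index formula.* Let $\xi$ be an $S_1$-equivariant complex vector bundle on $X_1$. The signature of the orbifold $X_1/S_1$ twisted by $\xi$ is an integer. By the index theorem [At, Ka], it equals
$$\sum_{(\lambda,F)}\int_{F/S_1}\operatorname{ch}_\lambda(\xi)\,\mathcal L_{\lambda,F},$$
summed over all $\lambda\in S_1$ and all components $F$ of $X_1^\lambda$. For $\lambda$ of odd order and $\dim F=2\mu-1$,
$$\mathcal L_{\lambda,F}=2^{\mu-1}\prod_a\frac{x_a}2\coth\frac{x_a}2\ \prod_b\frac{\zeta_be^{y_b}+1}{\zeta_be^{y_b}-1}.$$
The $x_a$ are the equivariant Pontryagin roots of $TF$. The $\zeta_b$ and $y_b$ are the eigenvalues of $\lambda$ and the equivariant Chern roots on the normal bundle, for an invariant complex structure compatible with the orientations.

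Let $L$ be the standard character of $S_1$, so that $\operatorname{ch}_\lambda(L)=\lambda e^s$. For $k$ prime to $p$, the polynomials $L^{p^a}-1$ and $(L^{kp^a}-1)/(L^{p^a}-1)$ are comaximal in $\mathbb Z_{(p)}[L]$, and so are their powers. Hence some element of $\mathbb Z_{(p)}[L]$ has $\operatorname{ch}_\lambda=1$ on the sectors and $\operatorname{ch}_\lambda=0$ on all other pairs $(\lambda,F)$. Twisting by it shows that the sum over the sectors of type 1 alone lies in $\mathbb Z_{(p)}$.

*Choice of $\xi$.* Let $j$ and $j'$ be the largest powers of $p$ dividing $m_1$ and $m_2$. Number the circles so that $j'\le j$. The maps $z\mapsto z_1$ and $z\mapsto z_2$ both generate the character group of $Z$. So there is $k\ge0$ such that $z_1$ acts trivially on
$$\xi=L^j\otimes(\Lambda^{j'}E_2)^{\otimes k}$$
for all $z\in Z$. The contributions of the sectors are then constant on $Z$-orbits. It remains to show that each class $g$ contributes $\kappa_g$ times a unit.

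*Characteristic classes.* Fix sectors $(t_2,F_2)$ and $(t_3,F_3)$ in $g$, and points $y\in F_2$ and $y'\in F_3$. Let $(\lambda,F_\lambda)$ run over the type-1 sectors of $g$, and write $\dim F_\lambda=2\mu_\lambda-1$. Then $t_2$ acts on the fibre $E_{1,y}$ with eigenvalues $\lambda^{-1}$ of multiplicities $\mu_\lambda$. In particular $\sum\mu_\lambda=m_1$.

Fix $\lambda$, put $t=(\lambda,t_2,t_3)$, and let $Q$ be the cell with vertices $F_\lambda,F_2,F_3$. For $i=2,3$, the manifold $Q_{1i}$ is a rational sphere. So in degrees less than $\dim Q_{1i}$, the map $H^*(BS_1;\mathbb Q)\to H^*_{S_1}(Q_{1i};\mathbb Q)$ is an isomorphism. Its inverse is restriction to a point of $Q_i$.

Apply this to the $t$-eigenbundles of $TX_{12}|_{Q_{12}}$ and of $E_2|_{Q_{13}}$. On $F_\lambda$ we have $TX_{12}=TX_1\oplus E_2$, so we obtain
$$TX_1|_{F_\lambda}\oplus U'\ \equiv\ U\oplus E_{1,y},\qquad U=T_yX_2,\quad U'=E_{2,y'}. \tag{3}$$
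Here representations are regarded as product bundles. The symbol $\equiv$ means that corresponding $t$-eigenbundles have the same ranks and the same rational $S_1$-equivariant characteristic classes. The circle $S_1$ acts trivially on $U$ and $U'$, so the action of $t$ on them does not depend on $\lambda$.

*Orientations.* Choose an invariant complex structure on the part of $U$ moved by $t$. This orients $F_2$, and hence orients $Q$ for every $\lambda$. By Lemma 5.2,
$$\int_{F_\lambda/S_1}s^{\mu_\lambda-1}=\pm\kappa_g,$$
with a sign independent of $\lambda$. The orientations of the moved parts of the two sides of (3) agree. Indeed, both come from the normal bundle of the connected manifold $Q_{12}$ in $X_{12}$.

*Two units.* Let $\ell(U)=\prod\frac{\zeta+1}{\zeta-1}$, the product being over the eigenvalues of $t$ on the moved part of $U$. Define $\ell(U')$ in the same way.

For each integer $a$, the component $Q'$ of $X^{t^a}$ containing $Q$ is a join. So
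$$\dim U^{t^a}+1=2m_2(Q')=\dim_{\mathbb R}(U')^{t^a}.$$
Thus $U$ and $U'$ have equally many eigenvalues of each order greater than one. It follows that $\epsilon=\ell(U)/\ell(U')$ is a unit.

On $F_\lambda$, the class $\operatorname{ch}_\lambda((\Lambda^{j'}E_2)^{\otimes k})$ is a constant $\epsilon'$, namely the trace of $t_3$ on $(\Lambda^{j'}U')^{\otimes k}$. It is a sum of $\binom{m_2}{j'}^k$ roots of unity of $p$-power order. Since $p\nmid\binom{m_2}{j'}$, it is a unit. Neither $\epsilon$ nor $\epsilon'$ depends on $\lambda$.

*Summation.* By (3), the sector $(\lambda,F_\lambda)$ contributes $\pm\epsilon\epsilon'\kappa_g$ times the coefficient of $s^{\mu_\lambda-1}$ in
$$\tfrac12\,\lambda^je^{js}\,s^{\mu_\lambda}\prod_{\lambda'}\Big(\frac{\lambda e^s+\lambda'}{\lambda e^s-\lambda'}\Big)^{\mu_{\lambda'}} .$$
Substituting $w=\lambda e^s$, this coefficient equals
$$\tfrac12\operatorname*{Res}_{w=\lambda}\ w^{j-1}\prod_{\lambda'}\Big(\frac{w+\lambda'}{w-\lambda'}\Big)^{\mu_{\lambda'}}dw .$$
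By the residue theorem, the sum over $\lambda$ is the coefficient of $\tau^j$ in
$$\tfrac12\prod_\lambda\Big(\frac{1+\lambda\tau}{1-\lambda\tau}\Big)^{\mu_\lambda}.$$
Modulo the maximal ideal of $v$, this series is $\frac12\big(\frac{1+\tau^j}{1-\tau^j}\big)^{m_1/j}$. The coefficient is therefore congruent to $m_1/j$, which is a unit. This proves (2). ∎

## 7. Joins with nontrivial centre

Let a manifold have finite fundamental group. Its *maximal $p$-cover* is the cover whose deck group is the largest $p$-group quotient of $\pi_1$. This cover has $H^1(\,\cdot\,;\mathbb F_p)=0$, and every isometry lifts to it.

**Proposition 7.1.** Let $X$ be a good join with $Z\ne1$, and let $\hat X$ be its maximal $p$-cover. Then:

- (a) $\hat X\ne X$.
- (b) Each $\hat X_i$ is a mod $p$ sphere.
- (c) Each $X_i$ has a point whose isotropy group $C\subset S_i$ satisfies $v(|C|\kappa)\ge0$.

*Proof.* We use induction on $\dim X$.

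**Statement (a) in a given dimension implies (b) and (c) in that dimension.** The good join $\hat X$ is its own maximal $p$-cover, so by (a) its centre is trivial. An element $z\in Z$ of order $p$ therefore acts on $\hat X$ as a nontrivial deck transformation, and so acts freely. Hence $\mathbb Z_p=\langle z_i\rangle\subset S_i$ acts freely on $\hat X_i$ for each $i$. Lemma 5.1(c) gives (b), and the deck group $P$ is cyclic by (F4).

The join $\hat X$ has only the trivial class, so Proposition 6.1 gives $v(|P|\kappa)\ge0$. A generator of $P$ has Lefschetz number $m_i\neq0$ on $\hat X_i/S_i$, which is a rational $\mathbb{CP}^{m_i-1}$. So it preserves an orbit. The image of this orbit in $X_i$ has isotropy group of order divisible by $|P|$. This proves (c).

**Proof of (a).** Suppose $H^1(X;\mathbb F_p)=0$. Number the circles so that $m_1\le m_2\le m_3$, and put $m=m_3$.

If $m=1$, then $X_{13}$ is a 3-manifold with $H^1(X_{13};\mathbb F_p)=0$, so it is a mod $p$ sphere. The group $\mathbb Z_p\subset S_1$ has both circles $X_1$ and $X_3$ as fixed components, which contradicts (F4). So $m\ge2$, and Lemma 5.1(a) gives $H_1(X_3;\mathbb Z_{(p)})=0$.

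*Step 1: a large isotropy group.* There are a class $g$ and an orbit in $X_3$, with isotropy group $C\subset S_3$, such that
$$v(|C|\,|Z_g|\,\kappa)\ge0. \tag{4}$$
In the first case of Proposition 6.1, take any class and any orbit, since $|Z|$ divides $|C|$. In the second case, a cell of $g$ is a good join of smaller dimension whose centre contains $Z$. Apply (c) to that cell.

*Step 2: $Z_g=Z$.* Let $\bar S=S_3/Z$, which acts on $X_3$. Let $\omega\in H^{2m-2}_{\bar S}(X_3;\mathbb Z_{(p)})$ be dual to the orbit from Step 1. Its image in
$$H^{2m-2}(X_3;\mathbb Z_{(p)})\cong H_1(X_3;\mathbb Z_{(p)})$$
is zero. By the Gysin sequence, $\omega=\bar s\,\omega'$ for some $\omega'\in H^{2m-4}_{\bar S}(X_3;\mathbb Z_{(p)})$, where $\bar s$ generates $H^2(B\bar S)$.

Rationally, $\bar s=|Z|s_3$ and $\omega=\pm s_3^{m-1}/(|C|\kappa)$. So rationally
$$\omega'=a\,s_3^{m-2},\qquad a=\pm\frac1{|Z|\,|C|\,\kappa}.$$

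The torus $\bar T=(S_1\times S_3)/Z$ acts on $X_{13}$, and it acts on $X_3$ through $\bar S$. Since $X_3\to X_{13}$ is $(2m-1)$-connected, the pullback of $\omega'$ extends to a class
$$\Omega\in H^{2m-4}_{\bar T}(X_{13};\mathbb Z_{(p)}).$$
Rationally we still have $\Omega=a\,s_3^{m-2}$.

Restricting $\Omega$ to a point $y\in X_1$, which is fixed by $S_3$, shows that $a\in\mathbb Z_{(p)}$. On the other hand, (4) gives $v(a)\le v(|Z_g|/|Z|)\le0$. So $a$ is a unit and $Z_g=Z$.

Thus $Z$ permutes the type-$i$ sectors of $g$ freely and preserves their multiplicities. These multiplicities add up to $m_i$. Hence $p$ divides every $m_i$.

*Step 3: a torsion class that is nontrivial on the centre.* Pull $\Omega$ back to $H^*_{S_1\times S_3}(X_1)=H^*_{S_1}(X_1)[s_3]$ and write it as
$$a\,s_3^{m-2}+\alpha\,s_3^{m-3}+\cdots,\qquad \alpha\in H^2_{S_1}(X_1;\mathbb Z_{(p)}).$$
The class $\alpha$ is torsion, because $\Omega$ is rationally $a\,s_3^{m-2}$.

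Let $Z'\subset S_1$ be the image of $Z$. The group $Z'\times S_3$ fixes every $y\in X_1$. It maps onto the circle $S_3\subset\bar T$ by $(z_1,w)\mapsto z_3^{-1}w$. So the restriction of $\Omega$ to $H^*(B(Z'\times S_3))$ at $y$ is $a(s_3+\sigma)^{m-2}$, where $\sigma$ generates $H^2(BZ')$. Comparing coefficients,
$$\alpha|_{BZ'}=a(m-2)\sigma\ne0, \tag{5}$$
because $p$ divides $m$ and $p$ is odd.

*Step 4: contradiction.* Since $m_1\ge3$, Lemma 5.1(a) shows that $\alpha$ extends to a torsion class in $H^2_{S_1\times S_2}(X_{12};\mathbb Z)$. At each $x\in X_{12}$, this class restricts to a character $\alpha_x$ of the isotropy group. The character has finite order, so it is trivial on circles. The value $\alpha_x(t)$ depends only on the component of $X_{12}^t$ containing $x$.

Choose sectors $(t_1,F_1)$ and $(t_2,F_2)$ in $g$, and points $y\in F_1$ and $y'\in F_2$. For every $z\in Z$, the sector $(z_1t_1,F_1)$ lies in $g$, so it is adjacent to $(t_2,F_2)$. Hence $y$ and $y'$ lie in one component of the fixed set of $(z_1t_1,t_2)$ in $X_{12}$. This gives
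$$\alpha_y(z_1t_1)=\alpha_{y'}(t_2)\qquad\text{for all } z\in Z.$$
So $\alpha_y$ is trivial on $Z'$, contradicting (5). ∎

## 8. Proof of Theorem A

In even dimensions $|\pi_1|\le2$ by Synge's theorem, so let $n$ be odd. Replace $M$ by its universal cover and $T$ by the lifted torus. The original fundamental group $\pi$ acts freely on $M$ and commutes with $T$. By Theorem C(1) and (F3), the set $M^T$ and the sets $M^K$, for $K$ of codimension one, are $\pi$-invariant rational spheres or are empty.

### Proof of A(3)

Let $n\equiv1\bmod4$. By (1), $m_0+\sum m_K$ is odd. So $M^T$ or some $M^K$ has dimension $\equiv1\bmod4$. Apply (F1) and (F6). The remaining assertions of A(3) follow from A(1), which we prove next.

### An invariant submanifold

Call $K$ a *weight* if $m_K>0$, and regard it as a point of $\mathbb P(\mathfrak t^*)$. By (1) and effectiveness, the weights span this projective space. By (F5) there are independent weights $K_1,K_2,K_3$ such that no other weight contains $H=(K_1\cap K_2\cap K_3)^0$.

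Choose circles $S_i\subset T$ with $S_i\subset K_j$ exactly when $j\neq i$. Let $\mathbb T=S_1\times S_2\times S_3$ act on $X=M^H$.

Since $\dim H\ge3$, every fixed component $Q\subset X$ of a finite subgroup of $\mathbb T$ is a rational sphere, by (F3). So every $Q_I$ is connected or empty. Borel's formula and the choice of $H$ give
$$\dim Q_I-\dim Q_\emptyset=\sum_{i\in I}(\dim Q_i-\dim Q_\emptyset). \tag{6}$$
In particular, $S_i$ acts nontrivially on $Q$ if and only if $Q_i\ne Q_\emptyset$.

We now arrange (J2). For $i=1,2,3$ in turn, let $a_i$ be the largest rotation number of $S_i$ on the normal bundle of the connected set $X^{S_i}$. Replace $X$ by the component of $X^{\mathbb Z_{a_i}}$ containing $X^{S_i}$, and replace $S_i$ by $S_i/\mathbb Z_{a_i}$.

The resulting $X$ is $\pi$-invariant, satisfies (J2), and has $X_\emptyset=M^T$. Each $S_i$ still acts nontrivially, and the statements about $Q$ remain true.

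Put $2m_i=\dim X_i-\dim X_\emptyset$, and number the circles so that $m_1\le m_2\le m_3$. By (6) and (F2), $X_3\to X_{13}$ is maximally connected and $\pi_1(X_{13})\cong\pi_1(X)$. Let $\zeta$ generate $\mathbb Z_p\subset S_1$.

**Lemma 8.1.** Every component $F$ of $X^\zeta\setminus X^{S_1}$ equals $Q_1$ for some good join $Q$. Moreover, $Q$ is a component of $X^t$ for an element $t=(\zeta,t_2,t_3)$ of order $p$.

*Proof.* By (J2), $F$ is a component of $X^\zeta$. The circle $S_1$ has no fixed point in $F$, so (6) gives $F\subset X_1$.

Choose $t_2,t_3$ so that $t$ fixes nonzero vectors in the normal bundles of $X_1$ in $X_{12}$ and in $X_{13}$ along $F$. Let $Q$ be the component of $X^t$ containing $F$. Since $Q_1$ is connected, $Q_1=F$, and so $Q_\emptyset=\emptyset$. No $S_i$ acts trivially on $Q$. By (6), $Q$ is a good join. ∎

Let $\Gamma\subset\pi$ have odd order, and let $p$ divide $|\Gamma|$. Let $N$ be the maximal $p$-cover of $X$, and let $G$ be the group of all lifts to $N$ of elements of $\Gamma$. The action of $\mathbb T$ lifts to $N$. The group $G$ acts freely and commutes with $\mathbb T$.

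**Proposition 8.2.** $N_{13}$ is a mod $p$ sphere.

*Proof.* Use $\mathbb F_p$ coefficients. The manifold $N_{13}$ is connected and $H^1(N_{13})=0$. This settles the case $\dim N_{13}=3$, so we may assume $\dim N_3\ge3$.

Choose $\gamma\in G$ of order $p$. Lemma 4.1 applies to $Y=N_{13}/\langle\gamma\rangle$, with $S=S_1$, $B=N_3/\langle\gamma\rangle$ and $m=m_1$.

Let $\eta\in H^1_S(Y)$ be the class of the cover $N_{13}\to Y$. Let $u\in H_S^2(Y)$ be its Bockstein, and let $u_0\in H^2(Y)$ be the underlying ordinary class. Then $u_0\ne0$, since otherwise $\pi_1(Y)$ would map onto $\mathbb Z_{p^2}$ and $H^1(N_{13})$ would be nonzero. On $B$ we have $u|_B=u_0|_B\otimes1$, and this is nonzero by maximal connectivity.

It follows that $u|_D\ne0$. Otherwise Lemma 4.1(b) would give $s^{m-1}u=c\,\tilde e$. Restricting to a point of $B$ would give $c=0$, and restricting to $B$ would then give $u|_B=0$.

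We claim that $\zeta$ moves the points of $N_{13}$ lying over some $x\in D$. Suppose not. Let $D_0$ be a component of $D$, and let $\tilde F$ be a component of its preimage. Then $\zeta$ fixes $\tilde F$. We show that $u_0|_{D_0}=0$.

- If $\gamma\tilde F\ne\tilde F$, the cover is trivial over $D_0$, so $u_0|_{D_0}=0$.
- Suppose $\gamma\tilde F=\tilde F$. By Lemmas 8.1 and 5.1(d), $\tilde F=\tilde Q_1$, where $\tilde Q$ is a good join and a component of $N^t$. This join is $\gamma$-invariant, and its centre contains $t$. Let $\hat Q$ be its maximal $p$-cover. By Proposition 7.1, the lifts of the powers of $\gamma$ form a $p$-group of order at least $p^2$ that acts freely on the mod $p$ sphere $\hat Q_1$. This group is cyclic, and the quotient is $D_0$. So the class of the cover $\tilde F\to D_0$ lifts to $\mathbb Z_{p^2}$ coefficients, and $u_0|_{D_0}=0$.

By the Gysin sequence, $u|_{D_0}$ is then a multiple of $s$. Its restriction to $B\langle\zeta\rangle$ at a point is zero, because $\zeta$ fixes $\tilde F$. So $u|_{D_0}=0$. As $D_0$ was arbitrary, this contradicts $u|_D\ne0$, and the claim follows.

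At the point $x$, the class $u$ restricts to a generator of $H^2(B\langle\zeta\rangle)$. So $u^m\ne0$. Since $u^m|_B=u_0^m|_B\otimes1$, Lemma 4.1(d) gives $u_0^m\ne0$. By Lemma 4.1(a), $e$ is a multiple of $u_0^m$, so it pulls back to zero on $N_{13}$. Applying Lemma 4.1(a) to $N_{13}$ finishes the proof. ∎

### Proof of A(1)

By Proposition 8.2 and (F4), the Sylow $p$-subgroups of $G$ are cyclic. Hence so are those of its quotient $\Gamma$. This holds for every prime dividing $|\Gamma|$, so an abelian $\Gamma$ is cyclic. ∎

### Proof of A(2)

All Sylow subgroups of $\Gamma$ are cyclic. So $\Gamma=\langle\alpha\rangle\rtimes\langle\beta\rangle$, with $\alpha$ and $\beta$ of coprime orders [Wo, Theorem 5.4.1]. Let $d$ be the order of the action of $\beta$ on $\langle\alpha\rangle$. Then $\langle\alpha,\beta^d\rangle$ is a normal cyclic subgroup of index $d$.

There are at least $r$ weights. By (1), it therefore suffices to show that $d$ divides $m_0$ and every $m_K$. We may assume $\alpha\ne1$.

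For a weight $K$, we use the Lefschetz count of Rong, Sun–Wang and Kennard; see [Ke, Proposition 5.1]. Put $V=M^K/T$. By the Smith–Gysin sequence, $H^*(V,M^T;\mathbb Q)$ is one-dimensional in $m_K$ even degrees and zero otherwise. The element $\alpha$ has odd order, so it acts trivially on this cohomology. It has no fixed point in $M^T$, so $\chi(V^\alpha)=m_K$.

The stabilizer in $\Gamma$ of a point of $V^\alpha$ acts freely on a circle, and so is cyclic. Thus $\beta^i$ can fix a point of $V^\alpha$ only if $d\mid i$. Every $\langle\beta\rangle$-orbit in $V^\alpha$ therefore has size divisible by $d$. Counting the cells of an equivariant triangulation gives $d\mid m_K$.

Finally suppose $m_0>0$, and let $p$ divide the order of $\alpha$. By Proposition 8.2, $N_\emptyset$ is a mod $p$ sphere of dimension $2m_0-1$. The Sylow $p$-subgroup $P$ of $G$ is normal and cyclic, and it acts freely on $N_\emptyset$. So the transgression
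$$H^{2m_0-1}(N_\emptyset;\mathbb Z_{(p)})\to H^{2m_0}(P;\mathbb Z_{(p)})\cong\mathbb Z/|P|$$
is onto and $G$-equivariant.

A lift of $\beta$ acts trivially on the left side, by (F1). If it acts on $P$ by $x\mapsto x^c$, it follows that $c^{m_0}\equiv1\bmod|P|$. So $\beta^{m_0}$ centralizes the $p$-part of $\langle\alpha\rangle$. This holds for every such $p$, so $d\mid m_0$. ∎
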